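\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}

\title{A short proof of the Sylvester-Gallai type theorems\\ for quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Shpilka proved that a finite set of quadratic forms, each irreducible or a square, spans a space
of bounded dimension if the common zeros of any two of them are zeros of a third. He also proved a
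version for three sets. We give a short proof of both theorems. It uses no classification of pairs
of quadratics and no linear Sylvester-Gallai theorem.

We restrict the forms to a generic plane and follow the intersection points of the resulting
curves as the plane is translated. A moving point on three curves forces a linear dependence among
three small subspaces, and a trace computation limits the number of such dependencies. The argument
is the same in every degree $d$. It bounds the algebraic rank by $O(d^6)$ for one set and by
$O(d^{12})$ for three.
\end{abstract}

\section{Introduction}\label{sec:intro}

By the Sylvester-Gallai theorem, a finite set of real points is collinear unless some line contains
exactly two of them. Kelly \cite{Kelly} showed that over $\C$ the same holds with ``coplanar'' in
place of ``collinear''. There is a variant for points of three colors, due to Edelstein and Kelly
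\cite{EK}, and there are robust variants that constrain only a fraction of the pairs
\cite{BDWY,DSW}.

Read dually, these are statements about zeros of linear forms, and in that form they are used in
polynomial identity testing. If three products add up to zero, then a point that kills a factor in
two of them kills a factor in the remaining one. When the factors are linear and the products are
coprime, it follows that the factors span a space of bounded dimension. With depth-$4$ circuits in
mind, Beecken, Mittmann and Saxena \cite{BMS} and Gupta \cite{Gupta} conjectured rank bounds for
factors of any bounded degree. The first non-linear cases of Gupta's conjectures were settled by the
following two theorems.

\begin{theorem}[Shpilka \cite{Shpilka}]\label{thm:quad-sg}
Let $Q_1,\ldots,Q_m$ be pairwise linearly independent quadratic forms over $\C$, each irreducible or
a square. Suppose that for all $i\ne j$ some $Q_k$ with $k\notin\{i,j\}$ vanishes on the common
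zeros of $Q_i$ and $Q_j$. Then $\dim\spn\{Q_1,\ldots,Q_m\}=O(1)$.
\end{theorem}

\begin{theorem}[Shpilka \cite{Shpilka}]\label{thm:quad-ek}
Let pairwise linearly independent quadratic forms over $\C$, each irreducible or a square, be
partitioned into three nonempty finite sets. Suppose that for any two forms from different sets,
some form in the remaining set vanishes on their common zeros. Then the span of all the forms has
dimension $O(1)$.\footnote{In \cite{Shpilka}, pairwise independence in Theorem~\ref{thm:quad-sg} is
assumed in a footnote, and nonemptiness in Theorem~\ref{thm:quad-ek} is implicit. Neither can be
dropped.}
\end{theorem}

The original proof classifies the ways in which a quadratic can lie in the radical of two others,
and then goes through the cases using robust linear Sylvester-Gallai theorems. This scheme was
extended to the product versions of the two theorems, where the third form may depend on the common
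zero \cite{PS20,PS21}, to robust versions \cite{PS22,GOS22}, and to cubics \cite{OS22}. Oliveira and
Sengupta \cite{OS24}, and then Garg, Oliveira and Sengupta \cite{GOS25a,GOS25b}, treated all degrees.
They use induction on the degree, in quotient rings built from the strong algebras of Ananyan and
Hochster \cite{AH}. Rank bounds for identities with any fixed number of products of quadratics were
obtained recently in \cite{GOSSS}.

\subsection{Our Results}

We give a direct proof of Theorems~\ref{thm:quad-sg} and~\ref{thm:quad-ek}. It never looks at the
shape of an individual form, so nothing would be gained by stating it only for quadratics. Call
$F_1,\ldots,F_m\in\C[x_1,\ldots,x_n]$ a \emph{coprime family of degree at most $d$} if the $F_i$ are
nonconstant, homogeneous, pairwise coprime, and of degree at most $d$. The \emph{rank} $r$ of the
family is the largest rank that its Jacobian matrix takes on $\C^n$. This is the same as its
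algebraic rank, or transcendence degree. Throughout,
\[
D=\binom{d+1}{2}.
\]

\begin{theorem}\label{thm:sg}
Let $F_1,\ldots,F_m$ be a coprime family of degree at most $d$. If no point of $\C^n$ is a zero of
exactly two of the $F_i$, then $r\le(4d^2+1)D^2+d-1$.
\end{theorem}

\begin{theorem}\label{thm:ek}
Let a coprime family of degree at most $d$ be partitioned into three sets, any two of which together
have at least $d$ members. Suppose that every point that is a zero of forms from two of the sets is
also a zero of a form from the third. Then $r\le 768\,d^4D^4$.
\end{theorem}

The linear span of the family has dimension at most $\binom{r+d}{d}$ (Lemma~\ref{lem:span}). The
forms in Theorems~\ref{thm:quad-sg} and~\ref{thm:quad-ek} are pairwise coprime, and three nonempty
sets meet the size condition when $d=2$. So those theorems are special cases of
Theorems~\ref{thm:sg} and~\ref{thm:ek}. In Theorem~\ref{thm:quad-sg} we get $r\le154$, and a span of
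dimension at most $\binom{156}{2}=12090$.

Theorem~\ref{thm:sg} also contains the product theorems of \cite{PS20,GOS25a} over $\C$. We are not
aware of an earlier bound on the rank that is polynomial in $d$.

\subsection{Proof Idea}

Restrict the forms to a generic affine plane, so that each $F_i$ defines a plane curve $C_i$. If we
translate the plane in a direction $v$, the equation of $C_i$ changes, to first order, by a
polynomial of degree less than $d$. Its coefficients are linear in $v$, so they span a space $U_i$
of at most $D$ linear functionals. For quadratics $D=3$.

Two curves that stand still meet in points that stand still. Hence the velocity of a point of
$C_i\cap C_j$, as a function of $v$, has its coordinates in $U_i+U_j$. If a \emph{moving} point lies
on three curves, this makes the three spaces linearly dependent, so they are far from orthogonal in
every inner product. Conversely, if $C_i$ moves and $C_j$ does not, then one of their intersection
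points moves, with at most $d-1$ exceptional $j$. The Sylvester-Gallai condition therefore makes the
$U_i$ correlated on average. But in a suitable inner product their average correlation is at most
$D^2/r$, and so $r$ is bounded.

The curves may be tangent, singular or nonreduced. To handle all of this at once we measure velocity
by a derivation of the field $\C$, so that ``standing still'' means ``being defined over the field
of constants''.

The second half of this plan is not new. Isotropic position goes back to Barthe \cite{Barthe} and
Forster \cite{Forster}, and our proof of it is the usual argument of Kempf and Ness \cite{KN}.
Playing it against the correlations forced by dependent triples is an idea of Dvir, Saraf and
Wigderson \cite{DSW-LCC}, which Dvir and Hu \cite{DH} applied to subspaces. The second-moment count
that we use appears, for vectors, in work of de Borbon and Panov \cite{dBP} and of Kroeker and Lund
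\cite{KL}; the latter also pass to a quotient first, as we do. Linearizing algebraic dependence by
derivations is classical \cite{Ingleton}, and first-order motions of configurations with many
collinear triples were studied in \cite{DGOS}. What we add is the passage from polynomials to the
spaces $U_i$ through moving intersection points.

\subsection{Organization}

Section~\ref{sec:prelim} collects standard tools, with proofs. Section~\ref{sec:structure}
constructs the spaces $U_i$ for an arbitrary coprime family. Theorem~\ref{thm:sg} is deduced in
Section~\ref{sec:sg} and Theorem~\ref{thm:ek} in Section~\ref{sec:ek}. Section~\ref{sec:conclusions}
lists some questions.

\section{Preliminaries}\label{sec:prelim}

We write $[m]=\{1,\ldots,m\}$. Vector spaces are complex and finite-dimensional, and inner products
are Hermitian. Besides linear algebra, we rely only on textbook facts: B\'ezout's theorem, Puiseux
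expansions, the constant rank theorem, the extension of derivations to algebraic extensions in
characteristic zero, and the fact that a holomorphic function on a compact Riemann surface is
constant.

\subsection{Facts from algebra}

\begin{lemma}\label{lem:span}
If the Jacobian of polynomials $F_1,\ldots,F_m$ of degree at most $d$ has maximal rank $r$, then
their span has dimension at most $\binom{r+d}{d}$.
\end{lemma}

\begin{proof}
Take a point $w$ where the Jacobian has rank $r$, and an $r$-dimensional subspace $T$ on which the
Jacobian at $w$ is injective. By the constant rank theorem, every value that $(F_1,\ldots,F_m)$
takes near $w$ is also taken on $w+T$. So a linear combination of the $F_i$ that vanishes on $w+T$
vanishes near $w$, and is zero. Restriction to $w+T$ thus embeds the span in the space of
polynomials of degree at most $d$ in $r$ variables.
\end{proof}

A \emph{derivation} of $\C$ is an additive map $\delta:\C\to\C$ with
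$\delta(\alpha\beta)=\alpha\,\delta\beta+\beta\,\delta\alpha$. We apply it to polynomials and power
series coefficient by coefficient, and to points coordinate by coordinate. Its kernel $\K$ is a
subfield of $\C$, and $\K$ is algebraically closed. Indeed, if $\alpha$ has minimal polynomial $h$
over $\K$, then $0=\delta(h(\alpha))=h'(\alpha)\,\delta\alpha$ and $h'(\alpha)\neq0$.

\subsection{Isotropic position}

For subspaces $U,U'$ of an inner product space, with orthogonal projections $P,P'$, put
\[
\tau(U,U')=\tr(PP')\ge 0.
\]
If $u\in U$ and $u'\in U'$ are unit vectors, then $P\succeq uu^*$ and $P'\succeq u'u'^*$, so
$\tau(U,U')\ge|\langle u,u'\rangle|^2$. In particular $\tau(U,U')\ge1$ when $U\cap U'\ne0$.

\begin{lemma}\label{lem:triple}
If $U_1+U_2$, $U_1+U_3$ and $U_2+U_3$ contain a common nonzero vector, then
\[
\tau(U_1,U_2)+\tau(U_1,U_3)+\tau(U_2,U_3)\ge 3/4.
\]
\end{lemma}

\begin{proof}
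We may assume that the pairwise intersections of the $U_i$ are zero. The sum $U_1+U_2+U_3$ is not
direct, since otherwise all three components of the common vector would vanish. Hence there are
linearly dependent unit vectors $u_i\in U_i$, $i\in[3]$. Their Gram matrix $G$ has trace $3$ and
rank at most $2$, so $3+2\sum_{i<j}|\langle u_i,u_j\rangle|^2=\tr(G^2)\ge9/2$.
\end{proof}

\begin{lemma}\label{lem:isotropic}
Let $U_1,\ldots,U_m$ be subspaces of dimension at most $D$ in a space $V$ of dimension $r\ge1$.
There is a nonzero quotient of $V$, with an inner product, in which the orthogonal projections $P_i$
onto the images of the $U_i$ satisfy $\sum_iP_i=\lambda I$ for some $\lambda\le Dm/r$.
\end{lemma}

\begin{proof}
For each nonzero quotient of $V$, divide the sum of the dimensions of the images of the $U_i$ by the
dimension of the quotient. Let $\lambda$ be the least of these ratios. Since $V$ is a candidate,
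$\lambda\le Dm/r$. Take a quotient of least dimension that attains $\lambda$, identify it with
$\C^s$, and write $U_i$ for the images. Then $\sum_i\dim U_i=\lambda s$. Every smaller nonzero
quotient $\C^s/W$ has a larger ratio, which means that
\begin{equation}\label{eq:stable}
\sum_i\dim(U_i\cap W)<\lambda\dim W\qquad\text{for all subspaces }0\ne W\ne\C^s.
\end{equation}

Let $B_i$ be a matrix whose columns form a basis of $U_i$, omitting those $i$ with $U_i=0$. On
positive definite $s\times s$ matrices of determinant $1$, consider
\[
\Phi(M)=\sum_i\log\det(B_i^*MB_i).
\]
We show that $\Phi$ attains its infimum. Take a minimizing sequence $M_t$, with eigenvalues
$\mu_1\le\cdots\le\mu_s$ that depend on $t$. After passing to a subsequence, corresponding
orthonormal eigenbases converge to a basis $b_1,\ldots,b_s$. Put $W_j=\spn\{b_1,\ldots,b_j\}$ and
\[
J_i=\{j: U_i\cap W_j\ne U_i\cap W_{j-1}\},
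\]
so that $|J_i|=\dim U_i$. In the basis $b$, the last nonzero coordinate of any nonzero vector of
$U_i$ has its index in $J_i$. So the minor of $B_i$ on the rows $J_i$ is nonzero in this basis, and
it stays bounded away from zero in the eigenbasis of $M_t$ for large $t$. By the Cauchy-Binet
formula, $\det(B_i^*M_tB_i)\ge c\prod_{j\in J_i}\mu_j$ for large $t$, with $c>0$ independent of $t$.
Let $c_j$ count the sets $J_i$ that contain $j$, so that $c_1+\cdots+c_j=\sum_i\dim(U_i\cap W_j)$.
Using $\sum_j\log\mu_j=0$ and summing by parts, we get
\[
\Phi(M_t)+O(1)\ \ge\ \sum_{j=1}^s(c_j-\lambda)\log\mu_j
=\sum_{j=1}^{s-1}\Big(\lambda j-\sum_i\dim(U_i\cap W_j)\Big)\log\frac{\mu_{j+1}}{\mu_j}.
\]
The coefficients on the right are positive by \eqref{eq:stable}, so the ratios $\mu_{j+1}/\mu_j$ are
bounded. As $\prod_j\mu_j=1$, the $M_t$ stay in a compact set of positive definite matrices, and a
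minimizer exists.

Change coordinates so that the minimizer is $I$, and use the standard inner product. Then
$P_i=B_i(B_i^*B_i)^{-1}B_i^*$. For every traceless Hermitian $H$, the derivative of $\Phi(e^{tH})$
at $t=0$ is $\tr(H\sum_iP_i)$, and it must vanish. Thus $\sum_iP_i$ is a scalar matrix, and its
trace is $\lambda s$.
\end{proof}

\section{Structure theorem for coprime families}\label{sec:structure}

The next theorem holds all the algebraic geometry that we need. It assumes no Sylvester-Gallai
condition. In the language of the introduction, $\cP$ is the set of moving intersection points and
$\xi_p$ is a coordinate of the velocity of $p$.

\begin{theorem}\label{thm:structure}
Let $F_1,\ldots,F_m$ be a coprime family of degree at most $d$ and rank $r$, with $m\geq2$. Put
$\Delta=D^2m/r$. There are subspaces $U_1,\ldots,U_m$ of an inner product space, not all zero, a
finite set $\cP\subset\C^n$, and nonzero vectors $\xi_p$ for $p\in\cP$, with the following
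properties.
\begin{enumerate}
\item\label{it:bezout} For $i\ne j$, the forms $F_i$ and $F_j$ have at most $d^2$ common zeros in
$\cP$.
\item\label{it:velocity} Each such common zero $p$ satisfies $\xi_p\in U_i+U_j$.
\item\label{it:moves} If $U_i\ne0$, then for all but at most $d-1$ indices $j$, either
$U_i\cap U_j\ne0$ or $F_i$ and $F_j$ have a common zero in $\cP$.
\item\label{it:trace} For every $i$ we have $\sum_{j}\tau(U_i,U_j)\le\Delta$.
\end{enumerate}
\end{theorem}

\subsection{A claim about plane curves}

\begin{claim}\label{cla:curves}
Let $\delta$ be a derivation of $\C$. Let $f,g\in\C[x,y]$ define curves with no common point at
infinity, and suppose that $\delta g=0$.
\begin{enumerate}
\item[(a)] If $\delta f=0$, then $\delta p=0$ for every common zero $p$ of $f$ and $g$.
\item[(b)] If $\delta p=0$ for every common zero $p$ of $f$ and $g$, and $\deg\delta f<\deg f$, then
$\delta f$ vanishes on the curve $g=0$.
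\end{enumerate}
\end{claim}

\begin{proof}
Let $\K$ be the kernel of $\delta$, so that $g\in\K[x,y]$. The curves have no common component,
since such a component would meet the line at infinity.

(a) Here $f$ and $g$ are coprime in $\K[x,y]$. The ideal they generate contains a nonzero polynomial
in $x$ alone and one in $y$ alone. As $\K$ is algebraically closed, the common zeros lie in $\K^2$.

(b) Let $X$ be an irreducible component of the curve $g=0$. It is defined over $\K$, again because
$\K$ is algebraically closed. View $\varphi=\delta f/f$ as a meromorphic function on the compact
Riemann surface that normalizes the projective closure of $X$. Its poles can lie only over zeros of
$f$ or at infinity.

A zero $p$ of $f$ on $X$ lies in $\K^2$ by assumption. So each branch of $X$ at $p$ has a Puiseux
parametrization $\gamma(t)\in\K[[t]]^2$. Since $\delta\gamma=0$, we have
\[
(\delta f)(\gamma(t))=\delta\big(f(\gamma(t))\big).
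\]
Applying $\delta$ to the coefficients of a power series cannot lower its order, so $\varphi$ has no
pole on this branch. At the points of $X$ at infinity the leading form of $f$ is nonzero, and
$\deg\delta f<\deg f$, so $\varphi$ vanishes there. Thus $\varphi$ is holomorphic and has a zero,
which forces $\varphi=0$.
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
\emph{The plane.} The common zeros of two coprime forms have codimension $2$ in projective space, so
a general projective line avoids them. We can therefore choose independent $e_1,e_2\in\C^n$ so that
no two of the binary forms $F_i(xe_1+ye_2)$ have a common zero other than $(0,0)$. As $m\ge2$, none
of these binary forms is identically zero. Let $\F\subset\C$ be the countable field generated by the
coordinates of $e_1,e_2$ and the coefficients of the $F_i$. Choose $w\in\C^n$ whose coordinates are
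algebraically independent over $\F$, and put
\[
f_i(x,y)=F_i(w+xe_1+ye_2),\qquad C_i=\{f_i=0\}\subset\C^2 .
\]
We identify $(x,y)$ with the point $w+xe_1+ye_2$ of $\C^n$. The leading form of $f_i$ is
$F_i(xe_1+ye_2)$. Hence $\deg f_i=\deg F_i$, and no two of the curves meet at infinity. In
particular they share no component, and by B\'ezout's theorem any two meet in at most $d^2$ points.

\medskip\noindent\emph{The subspaces.} Extend $w_1,\ldots,w_n$ to a transcendence basis of $\C$ over
$\F$. The partial derivatives $\partial/\partial w_\ell$ then extend to derivations of $\C$ that
vanish on $\F$. For $v\in\C^n$ let $\delta_v=\sum_\ell v_\ell\,\partial/\partial w_\ell$. This is a
derivation of $\C$, and it depends linearly on $v$. The coefficients of $f_i$ are polynomials in $w$
over $\F$, and differentiating them gives
\begin{equation}\label{eq:derivative}
\delta_vf_i=(\partial_vF_i)(w+xe_1+ye_2),
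\end{equation}
where $\partial_v$ is the directional derivative. So $\deg\delta_vf_i<\deg f_i\le d$, and
$\delta_vf_i$ is given by $D$ coefficients, each of which is a linear functional of $v$.

The minors of the Jacobian are polynomials over $\F$, so the Jacobian has rank $r$ at $w$. Take an
$r$-dimensional subspace $T_0\subseteq\C^n$ on which it is injective. For each $i$, the $D$
functionals above span a subspace of the dual space $T_0^*$. Apply Lemma~\ref{lem:isotropic} to these
$m$ subspaces. The quotient it provides is $T^*$ for some nonzero subspace $T\subseteq T_0$. Let
$U_i\subseteq T^*$ be the images. By construction, for $v\in T$,
\begin{equation}\label{eq:annihilate}
v\text{ is annihilated by }U_i\quad\Longleftrightarrow\quad\delta_vf_i=0 .
\end{equation}
The $U_i$ are not all zero: for $0\ne v\in T$, some constant term $(\partial_vF_i)(w)$ in
\eqref{eq:derivative} is nonzero. Property~\ref{it:trace} holds because
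\[
\sum_j\tr(P_iP_j)=\lambda\dim U_i\le\Delta .
\]

\medskip\noindent\emph{The points.} Let $\cP$ consist of the points $p=(\alpha,\beta)$ that lie on at
least two of the curves and satisfy $\delta_vp\ne0$ for some $v\in T$. At least one of the
functionals $v\mapsto\delta_v\alpha$ and $v\mapsto\delta_v\beta$ is then nonzero on $T$. Let
$\xi_p\in T^*$ be such a functional. Property~\ref{it:bezout} is the B\'ezout bound above.

Let $p\in\cP\cap C_i\cap C_j$ with $i\neq j$. If $v\in T$ is annihilated by $U_i+U_j$, then
$\delta_vf_i=\delta_vf_j=0$ by \eqref{eq:annihilate}, and $\xi_p(v)=0$ by Claim~\ref{cla:curves}(a).
Therefore $\xi_p\in U_i+U_j$, which is Property~\ref{it:velocity}.

Finally, let $U_i\neq0$ and fix $v\in T$ with $\delta_vf_i\ne0$. Suppose that $U_i\cap U_j=0$ and
that $C_i\cap C_j$ contains no point of $\cP$. Since the sum $U_i+U_j$ is direct, there is $v'\in T$
such that $v'-v$ is annihilated by $U_i$ and $v'$ is annihilated by $U_j$. Thus
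$\delta_{v'}f_i=\delta_vf_i$ and $\delta_{v'}f_j=0$. Also $\delta_{v'}p=0$ for all
$p\in C_i\cap C_j$. By Claim~\ref{cla:curves}(b), the polynomial $\delta_vf_i$ vanishes on $C_j$.
This polynomial is nonzero, has degree at most $d-1$, and does not depend on $j$. As the curves
share no component, it vanishes on at most $d-1$ of them. This proves Property~\ref{it:moves}.
\end{proof}

Call an index $i$ \emph{active} if $U_i\ne0$, and let $a\ge1$ be the number of active indices. For
$p\in\cP$, let $m_p$ be the number of forms that vanish at $p$. We will use the theorem through the
following two estimates.

\begin{corollary}\label{cor:count}
In the setting of Theorem~\ref{thm:structure}:
\begin{enumerate}
\item[(a)] If $i$ is active, then all but at most $d-1+\Delta$ indices $j\in[m]$ are such that
$j\ne i$ and $F_i,F_j$ have a common zero in $\cP$.
\item[(b)] $\displaystyle\sum_{p\in\cP:\ m_p\ge3}m_p(m_p-1)\le4d^2a\Delta$.
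\end{enumerate}
\end{corollary}

\begin{proof}
(a) By Property~\ref{it:trace}, at most $\Delta$ indices $j$ have $U_i\cap U_j\ne0$, and $j=i$ is
among them. Now use Property~\ref{it:moves}.

(b) Let $m_p\ge3$. By Property~\ref{it:velocity}, Lemma~\ref{lem:triple} applies to any three of the
forms that vanish at $p$. Averaging over these triples, the mean of $\tau(U_i,U_j)$ over the
$m_p(m_p-1)$ ordered pairs of distinct forms vanishing at $p$ is at least $1/4$. By
Property~\ref{it:bezout}, each pair occurs for at most $d^2$ points $p$. So the sum in (b) is at most
$4d^2\sum_{i,j}\tau(U_i,U_j)$. Only active $i$ contribute, and each contributes at most $\Delta$ to
$\sum_{i,j}\tau(U_i,U_j)$.
\end{proof}

\section{Sylvester-Gallai theorem}\label{sec:sg}

\begin{proof}[Proof of Theorem~\ref{thm:sg}]
The case $m=1$ is trivial, so we may apply Theorem~\ref{thm:structure}. Count the ordered pairs
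$(i,j)$, $i\neq j$, for which $F_i$ and $F_j$ have a common zero $p\in\cP$. By hypothesis every such
$p$ has $m_p\ge3$. The two parts of Corollary~\ref{cor:count} bound the count from below and from
above:
\begin{equation}\label{eq:final}
a\,(m-(d-1)-\Delta)\le4d^2a\Delta .
\end{equation}
Hence $m\le(4d^2+1)D^2m/r+d-1$. Multiplying by $r/m$, which is at most $1$, gives
$r\le(4d^2+1)D^2+d-1$.
\end{proof}

Together with Lemma~\ref{lem:span}, this proves Theorem~\ref{thm:quad-sg}.

\begin{remark}\label{rem:robust}
Suppose only that for every $i$ there are at least $\varepsilon m$ indices $j\ne i$ such that each
common zero of $F_i$ and $F_j$ is a zero of a third form. Counting just those pairs gives
\eqref{eq:final} with $\varepsilon m$ in place of the first $m$. So
$r\le((4d^2+1)D^2+d-1)/\varepsilon$. For quadratics the span then has dimension
$O(1/\varepsilon^2)$, which recovers the robust theorems of \cite{PS22,GOS22}.
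\end{remark}

\section{Edelstein-Kelly theorem}\label{sec:ek}

The three sets may have very different sizes. To deal with this we count pairs that have a member
outside the largest set, and we first check that many such members are active.

\begin{proof}[Proof of Theorem~\ref{thm:ek}]
The origin is a zero of every form, so the hypotheses force all three sets to be nonempty. Apply
Theorem~\ref{thm:structure} to the whole family. Let $[m]=\cT_1\cup\cT_2\cup\cT_3$ be the partition,
with $\cT_1$ a largest set. Put $\cS=\cT_2\cup\cT_3$, and let $b$ be the number of active indices in
$\cS$.

\begin{claim}\label{cla:active}
$|\cS|\le2Db$.
\end{claim}

\begin{proof}
Choose an active index $i$, taking it from $\cT_1$ if possible. At least $|\cS|$ indices lie outside
the set containing $i$. The active ones among them all belong to $\cS$, so there are at most $b$ of
them.

Consider the inactive ones. By Property~\ref{it:moves}, all but at most $d-1$ of these $j$ are such
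that $F_i$ and $F_j$ have a common zero $p\in\cP$. Since $\xi_p\ne0$ and $U_j=0$,
Property~\ref{it:velocity} shows that all other forms vanishing at $p$ are active. In particular $p$
determines $j$. Moreover, $p$ is a zero of some $F_k$ from the set containing neither $i$ nor $j$,
and this $k$ is active. There are at most $b$ choices for $k$, and then at most $d^2$ choices for
$p$. Altogether,
\[
|\cS|\le b+(d-1)+d^2b .
\]
As $|\cS|\ge d$, this forces $b\ge1$. Hence $|\cS|\le(d^2+d)b=2Db$.
\end{proof}

We may assume that $r\ge4(D^2+d)$, since otherwise we are done. As $m\geq r$, this gives
$d-1+\Delta\le m/4$. In the sums below, $p$ ranges over the points of $\cP$ that are zeros of forms
from all three sets. Let $s_p$ be the number of $i\in\cS$ with $F_i(p)=0$. Then $m_p\ge3$ and
$s_p\ge2$.

Each of $\cT_2,\cT_3$ has at most $m/2$ elements. By Corollary~\ref{cor:count}(a), for every active
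$i\in\cS$ the form $F_i$ has a common zero in $\cP$ with at least $m/2-m/4$ forms from the other two
sets. By hypothesis, these zeros are in the range of summation. So Claim~\ref{cla:active} gives
\[
\sum_ps_pm_p\ge\frac{bm}{4}\ge\frac{|\cS|\,m}{8D}.
\]
On the other hand, by Property~\ref{it:bezout} and by Corollary~\ref{cor:count}(b) with $a\le m$,
\[
\sum_ps_p^2\le2\sum_ps_p(s_p-1)\le2d^2|\cS|^2,
\qquad
\sum_pm_p^2\le\frac32\sum_pm_p(m_p-1)\le\frac{6d^2D^2m^2}{r}.
\]
The Cauchy-Schwarz inequality now yields $1/(64D^2)\le12d^4D^2/r$, that is, $r\le768\,d^4D^4$.
\end{proof}

Together with Lemma~\ref{lem:span}, this proves Theorem~\ref{thm:quad-ek}.

\begin{remark}
The size condition in Theorem~\ref{thm:ek} cannot be omitted once $d\ge3$. The three sets
\[
\{x\},\qquad\{y\},\qquad\{x^3+y^3+xyz_i: i\in[N]\}
\]
consist of irreducible forms. Any two forms from different sets have the zero set $x=y=0$, on which
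all the forms vanish. Yet the rank is $N+2$. So the colored statement in general degree, as
formulated in \cite[Conjecture 30]{Gupta} and in the introduction of \cite{GOS25b}, has to be read
with a proviso that excludes such small sets.
\end{remark}

\section{Conclusions and future research}\label{sec:conclusions}

Both quadratic theorems come down to counting the moving intersection points of a generic plane
section. We made no effort to optimize the bounds. It would be interesting to know whether the rank
in Theorem~\ref{thm:sg} is $O(d)$, and whether the dimension of the span, for which we obtain
$d^{O(d)}$, is polynomial in $d$.

Identities with more than three products lead to conditions on the common zeros of three or more
forms. A natural first step would be to replace the plane by a generic affine space of higher
dimension. That calls for an analog of Property~\ref{it:moves} of Theorem~\ref{thm:structure}, and we
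leave it open.

\begin{thebibliography}{99}
\small

\bibitem{AH} T.~Ananyan and M.~Hochster, Small subalgebras of polynomial rings and Stillman's
conjecture, \emph{J. Amer. Math. Soc.} 33 (2020).

\bibitem{BDWY} B.~Barak, Z.~Dvir, A.~Wigderson and A.~Yehudayoff, Rank bounds for design matrices
with applications to combinatorial geometry and locally correctable codes, STOC 2011.
arXiv:1009.4375.

\bibitem{Barthe} F.~Barthe, On a reverse form of the Brascamp-Lieb inequality,
\emph{Invent. Math.} 134 (1998).

\bibitem{BMS} M.~Beecken, J.~Mittmann and N.~Saxena, Algebraic independence and blackbox identity
testing, \emph{Inform. and Comput.} 222 (2013).

\bibitem{dBP} M.~de Borbon and D.~Panov, The Hirzebruch quadratic form of a hyperplane arrangement
and flat logarithmic connections, preprint.

\bibitem{DGOS} Z.~Dvir, A.~Garg, R.~Oliveira and J.~Solymosi, Rank bounds for design matrices with
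block entries and geometric applications, \emph{Discrete Analysis} (2018). arXiv:1610.08923.

\bibitem{DH} Z.~Dvir and G.~Hu, Sylvester-Gallai for arrangements of subspaces,
\emph{Discrete Comput. Geom.} 56 (2016).

\bibitem{DSW} Z.~Dvir, S.~Saraf and A.~Wigderson, Improved rank bounds for design matrices and a new
proof of Kelly's theorem, \emph{Forum Math. Sigma} 2 (2014). arXiv:1211.0330.

\bibitem{DSW-LCC} Z.~Dvir, S.~Saraf and A.~Wigderson, Breaking the quadratic barrier for 3-LCC's
over the reals, STOC 2014.

\bibitem{EK} M.~Edelstein and L.~M.~Kelly, Bisecants of finite collections of sets in linear spaces,
\emph{Canad. J. Math.} 18 (1966).

\bibitem{Forster} J.~Forster, A linear lower bound on the unbounded error probabilistic
communication complexity, \emph{J. Comput. System Sci.} 65 (2002).

\bibitem{GOS22} A.~Garg, R.~Oliveira and A.~K.~Sengupta, Robust radical Sylvester-Gallai theorem for
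quadratics, SoCG 2022. arXiv:2203.05532.

\bibitem{GOS25a} A.~Garg, R.~Oliveira and A.~K.~Sengupta, Uniform bounds on product Sylvester-Gallai
configurations, SoCG 2025.

\bibitem{GOS25b} A.~Garg, R.~Oliveira and A.~K.~Sengupta, Rank bounds and PIT for
$\Sigma^3\Pi\Sigma\Pi^d$ circuits via a non-linear Edelstein-Kelly theorem, arXiv:2504.14729.

\bibitem{GOSSS} A.~Garg, R.~Oliveira, A.~K.~Sengupta, N.~Shalmon and A.~Shpilka, Rank bounds and
polynomial-time PIT for $\Sigma^k\Pi\Sigma\Pi^2$ circuits, ECCC TR26-084 (2026).

\bibitem{Gupta} A.~Gupta, Algebraic geometric techniques for depth-4 PIT \& Sylvester-Gallai
conjectures for varieties, ECCC TR14-130 (2014).

\bibitem{Ingleton} A.~W.~Ingleton, Representation of matroids, in \emph{Combinatorial Mathematics
and its Applications}, Academic Press, 1971.

\bibitem{Kelly} L.~M.~Kelly, A resolution of the Sylvester-Gallai problem of J.-P.~Serre,
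\emph{Discrete Comput. Geom.} 1 (1986).

\bibitem{KN} G.~Kempf and L.~Ness, The length of vectors in representation spaces, in
\emph{Algebraic Geometry}, Lecture Notes in Math. 732, Springer, 1979.

\bibitem{KL} M.~E.~Kroeker and B.~Lund, Ordinary lines, point degrees, and matroid density,
arXiv:2610.21415.

\bibitem{OS22} R.~Oliveira and A.~K.~Sengupta, Radical Sylvester-Gallai theorem for cubics,
FOCS 2022. ECCC TR22-131.

\bibitem{OS24} R.~Oliveira and A.~K.~Sengupta, Strong algebras and radical Sylvester-Gallai
configurations, STOC 2024. arXiv:2310.03993.

\bibitem{PS20} S.~Peleg and A.~Shpilka, A generalized Sylvester-Gallai type theorem for quadratic
polynomials, CCC 2020. arXiv:2003.05152.

\bibitem{PS21} S.~Peleg and A.~Shpilka, Polynomial time deterministic identity testing algorithm for
$\Sigma^{[3]}\Pi\Sigma\Pi^{[2]}$ circuits via Edelstein-Kelly type theorem for quadratic
polynomials, STOC 2021.

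\bibitem{PS22} S.~Peleg and A.~Shpilka, Robust Sylvester-Gallai type theorem for quadratic
polynomials, SoCG 2022. arXiv:2202.04932.

\bibitem{Shpilka} A.~Shpilka, Sylvester-Gallai type theorems for quadratic polynomials,
\emph{Discrete Analysis} 2020:13. arXiv:1904.06245.

\end{thebibliography}

\end{document}
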